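\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathbf F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\st}{\mathrm{st}}

\title{A complexity dichotomy for constraint satisfaction over superpositions of posets, linear orders and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify satisfiability problems whose constraints may mix any number of partial orders, linear orders and generic relations of any arity. Let $B$ be a free superposition of finitely many copies of the random partial order, copies of $(\Q;<)$, and transitive finitely bounded homogeneous structures with free amalgamation. We show that the CSP of every first-order reduct of $B$ is in P or NP-complete, with the border predicted by the Bodirsky--Pinsker conjecture. The border is decidable.

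The proof needs no classification of the reducts of $B$. All tractable cases that are not temporal CSPs are solved by one algorithm, which calls a finite-domain relaxation polynomially many times.
\end{abstract}

\section{Introduction}

The events of a distributed computation are usually related in several ways at once. They are partially ordered by causality, linearly ordered by clocks or priorities, and linked by relations such as conflict. A single constraint may mention all of these.

Complexity classifications have mostly treated one kind of relation at a time. There are dichotomies for a linear order \cite{BK10}, a graph \cite{BP15,BMPP}, a tournament \cite{MP} and, by Kompatscher and Pham, a partial order \cite{KP}. More recent work covers expansions of homogeneous hypergraphs \cite{MNP} and edge-colouring problems with forbidden cliques \cite{BFHP}. All are cases of the conjecture of Bodirsky and Pinsker that the CSP of a reduct of a finitely bounded homogeneous structure is in P or NP-complete; see \cite{FP} for its current status.

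These results do not combine, because a superposition has many reducts that do not come from its factors. Already the reducts of two independent linear orders are an open problem in \cite{BJMMS}, and free amalgamation classes are proposed as a goal in \cite{BMPP}. There is also an algorithmic obstacle. Graph problems are solved by a reduction to a finite-domain CSP on orbits \cite{BM}, whereas temporal problems need greedy algorithms.

We prove the conjecture for all reducts of arbitrary superpositions of partial orders, linear orders and transitive free amalgamation classes. This contains the dichotomy of \cite{KP}. The main idea is to work with solutions of a relaxation, which we call pseudo-solutions. They can be found in polynomial time even when the finite-domain CSP on orbits is NP-hard, and polymorphisms can still be applied to them. We combine polynomially many pseudo-solutions into one in which all linear orders are determined. We then show that, once the orders are determined, the remaining problem has a cyclic polymorphism.

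Several ingredients have precedents. The relaxation is a free structure in the sense of \cite{BBKO}. Proposition~\ref{prop:selector} adapts the ambiguity argument of \cite{BKOPP}. Our cut rules are related to the temporal operations of \cite{BK10} and to the cut-homotopies of \cite{BFHP}. Contracting a set of variables that has no minimum goes back to \cite{BK10}, and refuting a trivial factor by building a semilattice on it is familiar from \cite{MP}. The dichotomies for finite templates \cite{Bul,Zhuk} and for temporal templates \cite{BK10} are used as black boxes. We do not prove the full conjecture. In particular, ground structures with unary predicates, equivalence relations or trees are not covered.

Section~\ref{sec:prelim} defines the problems and Section~\ref{sec:alg} develops the algebraic tools. Section~\ref{sec:pre} separates off the temporal case. Sections~\ref{sec:orders} and~\ref{sec:cyclic} deal with the linear orders and with the other relations. Section~\ref{sec:algorithm} gives the algorithm, and Section~\ref{sec:main} collects the results.

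\section{Preliminaries}\label{sec:prelim}

\subsection{$\C$-SAT($\Phi$)}

Fix $r\ge1$ and a class $\A$ of finite structures in a finite relational language. We assume that $\A$ is defined by finitely many forbidden induced substructures, contains a one-element structure and is closed under free amalgamation. We also assume that all relations have arity at least two and contain only tuples of pairwise distinct elements.

Let $\C$ be the class of finite structures that consist of a member of $\A$, linear orders $<_1,\dots,<_r$, and strict partial orders $\sqsubset_1,\dots,\sqsubset_r$ with ${\sqsubset_i}\subseteq{<_i}$. The word \emph{order} on its own always refers to the linear orders. Let $\Phi$ be a finite set of quantifier-free formulas in this language.

\medskip\noindent
\fbox{\parbox{0.96\textwidth}{
\textbf{$\C$-SAT($\Phi$):}\\
\textsc{Instance}: A finite set $V$ of variables and constraints on $V$ taken from $\Phi$.\\
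\textsc{Question}: Does some map from $V$ to a member of $\C$ satisfy all constraints?}}
\medskip

\begin{example}
If $\Phi$ mentions only $\sqsubset_1$, we get the Poset-SAT problems of \cite{KP}. If it mentions only $<_1$, we get the temporal CSPs. For $\A$ we may take graphs, $K_n$-free graphs, hypergraphs, or several of these at once. A generic tournament is definable from a graph and an order.
\end{example}

\begin{example}
With an edge relation $E$, the set $\Phi$ may contain formulas such as
\[(x\sqsubset_1y\wedge E(y,z))\to(x\sqsubset_2z\vee y<_3x\vee z<_3x).\]
\end{example}

\begin{theorem}\label{thm:main}
Every problem $\C$-SAT$(\Phi)$ is in P or NP-complete.
\end{theorem}

\subsection{$\C$-SAT($\Phi$) as CSP}

The class $\C$ is finitely bounded and has strong amalgamation. Let $B$ be its Fra\"iss\'e limit. The problems $\C$-SAT$(\Phi)$ are exactly the problems $\CSP(\Gamma)$ for first-order reducts $\Gamma$ of $B$ in a finite language. We fix such a $\Gamma$. Every superposition as in the abstract is a reduct of some $B$ of this form.

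The class $\C$ is Ramsey. Indeed, the linearly ordered members of $\A$ form a Ramsey class \cite{NR}, and so do posets with a linear extension \cite{PTW}. Free superpositions of ordered Ramsey classes with strong amalgamation are Ramsey \cite{Bod14}. The extra order on $\A$ can be dropped by applying this to structures in which it equals $<_1$.

A set is \emph{bare} if no relation of $\A$ and no $\sqsubset_i$ holds on it. We will often use two constructions inside $\C$. We can form disjoint unions, interleaving each order arbitrarily; the parts are then \emph{unrelated}. We can also replace an element by a bare set of \emph{twins}, which are consecutive in every order and inherit its relations.

A \emph{type} on a finite set $t$ is an $\Aut(B)$-orbit of maps $t\to B$. It is \emph{injective} if these maps are. Fix $k\ge3$ larger than all arities of $B$ and $\Gamma$ and than the sizes of the forbidden substructures. A family of types on the subsets of $V$ of size at most $k$ that is compatible with restriction is then realised by a map $V\to B$.

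\section{The universal-algebraic approach}\label{sec:alg}

\subsection{Polymorphisms and Ramsey theory}

For maps $g,g'$ from a countable set to $B$, write $g\cong g'$ if they have the same type on every finite subset. The types of such maps form a compact space. A map $f:B^m\to B$ is \emph{equivariant} if $f(\alpha x_1,\dots,\alpha x_m)\cong f$ for all $\alpha\in\Aut(B)$. The type of $f(u^1),\dots,f(u^l)$ then depends only on the type of $u^1,\dots,u^l$.

By \cite{KPT}, every continuous action of $\Aut(B)$ on a nonempty compact space has a fixed point. This gives the following form of canonisation (cf.\ \cite{BPT}).

\begin{lemma}\label{lem:canon}
Every nonempty closed set of types of maps $B^m\to B$ that is invariant under all substitutions $f\mapsto f(\alpha x_1,\dots,\alpha x_m)$ contains the type of an equivariant map.
\end{lemma}

For $\pi:[m]\to[n]$, the \emph{minor} $f^\pi$ is $f(x_{\pi(1)},\dots,x_{\pi(m)})$. We write $\hat f(x)=f(x,\dots,x)$.

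\begin{definition}
A \emph{selector} assigns to each $m$-ary equivariant polymorphism $f$ of $\Gamma$ a number $\xi(f)\in[m]$, depending only on the type of $f$, such that $\xi(f^\pi)=\pi(\xi(f))$ for all $\pi$.
\end{definition}

It suffices to require this for maps $\pi$ into $[2]$, since these separate the elements of $[n]$.

\subsection{Model-complete cores}

The structure $\Gamma$ is homomorphically equivalent to a model-complete core $\Delta$, that is, a structure whose endomorphisms agree with automorphisms on every finite set \cite{Bod07}. We may take $\Delta$ to be an induced substructure of $\Gamma$. A polymorphism $s$ of $\Delta$ is \emph{pseudo-Siggers} if
\[u\,s(x,y,x,z,y,z)=v\,s(y,x,z,x,z,y)\]
for some $u,v\in\End(\Delta)$. Let $\pi_1,\pi_2:[6]\to[3]$ describe these two minors. They differ in every coordinate.

\begin{proposition}\label{prop:selector}
If $\Delta$ has a pseudo-Siggers polymorphism, then $\Gamma$ has no selector.
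\end{proposition}

\begin{proof}
Write $g\leadsto g'$ if on every finite set $g'=u\circ g$ for some $u\in\End(\Gamma)$. Call $g$ \emph{tight} if, for each finite restriction $g_0$ of $g$, $g_0\leadsto g'$ implies $g'\leadsto g_0$. Let $M$ be the set of tight equivariant polymorphisms. It is closed under minors, and $\leadsto$ is an equivalence relation $\approx$ on it.

Let $h:\Gamma\to\Delta$ be a homomorphism. For $u\in\End(\Gamma)$, the restriction of $hu$ to $\Delta$ agrees with an automorphism on each finite set. Hence maps into $\Delta$ are tight, and tuples in the same $\Aut(\Delta)$-orbit are related by $\leadsto$. Precomposing the pseudo-Siggers polymorphism with $h$ and applying Lemma~\ref{lem:canon}, we obtain $s\in M$ with $s^{\pi_1}\approx s^{\pi_2}$.

We need a lifting property.
\begin{itemize}
\item[$(*)$] Let $f\in M$, let $f_1,\dots,f_N$ be minors of $f$, and let $g_1,\dots,g_N$ be equivariant with $(f_1,\dots,f_N)\leadsto(g_1,\dots,g_N)$. Then there is $f'\approx f$ in $M$ whose corresponding minors satisfy $f'_l\cong g_l$ for all $l$.
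\end{itemize}
Indeed, the types of maps $f'$ with $f\leadsto f'$ and $f'_l\cong g_l$ form a closed invariant set. It is nonempty by compactness, so Lemma~\ref{lem:canon} applies.

Suppose that $\xi$ is a selector. For $f\in M$ put $A(f)=\{\xi(f'):f'\in M,\ f'\approx f\}$. By $(*)$ we have $A(f^\pi)=\pi(A(f))$.

We claim that $|A(f)|$ is bounded. Otherwise, by taking minors, we find for each $N$ and each nonempty $X\subseteq\{1,2\}^N$ some $f_X\in M$ with arguments indexed by $X$ and $A(f_X)=X$. Let $f_{X,l}$ be its binary minor along $x\mapsto x_l$. By equivariance, the joint type of $(f_{X,1},\dots,f_{X,N})$ is given by a table with $O(N^k)$ entries from a fixed finite set. So for large $N$ two sets $X,Y$ with $X\not\subseteq Y$ give the same joint type. Take $x\in X\setminus Y$ and $f'\approx f_X$ with $\xi(f')=x$. By $(*)$ there is $f''\approx f_Y$ with $f''_l\cong f'_l$ for all $l$. Then $\xi(f'')\in Y$ has $l$-th coordinate $\xi(f'_l)=x_l$ for every $l$, a contradiction.

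Choose $f\in M$, of arity $n$, with $|A(f)|$ maximal, and fix $i\in A(f)$. For $g\in M$ of arity $m$ let
\[g*f=g\bigl(f(x_{1,1},\dots,x_{1,n}),\dots,f(x_{m,1},\dots,x_{m,n})\bigr)\in M.\]
Its minor along $[m]\times[n]\to[n]$ is $\hat g\circ f\approx f$. So $A(g*f)$ projects onto $A(f)$, and by maximality it does so bijectively. Let $\zeta(g)$ be the unique $j$ with $(j,i)\in A(g*f)$. Then $\zeta(g^\pi)=\pi(\zeta(g))$, and $g\approx g'$ implies $\zeta(g)=\zeta(g')$. Hence $\pi_1(\zeta(s))=\pi_2(\zeta(s))$, which is impossible.
\end{proof}

\subsection{Rules and placements}

An $m$-ary \emph{rule} takes $m$ types on a finite set $t$ and returns a type on $t$. It must commute with restriction to subsets. It must also preserve $\Gamma$: an atomic $\Gamma$-formula that holds in all inputs holds in the output. Rules may be partial and may depend on the names of the variables.

A rule is \emph{canonical} if it is total and commutes with renaming. Canonical rules form a clone. Applied to the $m$ projections $B^m\to B$, a canonical rule yields a polymorphism whose type is invariant under $\Aut(B)^m$. We identify the two.

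A \emph{placement} takes $m$ types on $t$ and returns a type on $t\times[m]$. It must commute with restriction and induce the $l$-th input on the $l$-th \emph{copy} $t\times\{l\}$. A placement and an equivariant polymorphism $f$ give a rule: realise the joint type in $B$ and apply $f$ to the $m$ copies of each variable. The \emph{stacked} placement is the disjoint union in which copy $l$ precedes copy $l+1$ in all orders. It gives a canonical rule $f^{\st}$.

\subsection{Pseudo-solutions}

Let $d$ be the number of types on $k+1$ points and let $p>d$ be a prime. An operation is \emph{cyclic} if it is invariant under rotation of its arguments. Let $\mathcal V$ be the variety generated by all algebras of size at most $d$ with one cyclic $p$-ary operation. Its free algebra $\F(X)$ over a finite set $X$ is finite, and every map $X\to Y$ extends to a homomorphism $\F(X)\to\F(Y)$.

Consider an instance with variable set $V$, and let $\ell\in\{k,k+1\}$. A \emph{list system} gives a set $L(t)$ of types for each $t\subseteq V$ with $|t|\le\ell$. The lists must be closed under restriction, and their members must satisfy all constraints whose variables lie in $t$.

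\begin{definition}
An \emph{$\ell$-pseudo-solution} in $L$ is a family $\varphi_t\in\F(L(t))$ such that, for $t'\subseteq t$, the homomorphism induced by restriction sends $\varphi_t$ to $\varphi_{t'}$.
\end{definition}

We attribute a property to a pseudo-solution if all types in its lists have it. A solution is a pseudo-solution with one-element lists.

\begin{lemma}\label{lem:pseudo}
The existence of a pseudo-solution in given lists is decidable in polynomial time. If $L$ and $L'$ have pseudo-solutions and $g$ is a rule defined on all $L(t)\times L'(t)$, then the lists $g(L(t),L'(t))$ have one as well.
\end{lemma}

\begin{proof}
Let $T$ be the set of types on $[1],\dots,[k+1]$. The first question is a CSP over the fixed finite domain $\F(T)$. Its relations are subalgebras generated by lists and graphs of homomorphisms between these. They are preserved by a cyclic operation, so this CSP is in P \cite{Bul,Zhuk}.

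For $\varphi=s(a_1,\dots,a_m)\in\F(X)$ and $\psi=s'(b_1,\dots,b_n)\in\F(Y)$ put
\[\varphi\otimes\psi=s\bigl(s'((a_1,b_1),\dots,(a_1,b_n)),\dots,s'((a_m,b_1),\dots,(a_m,b_n))\bigr).\]
This element of $\F(X\times Y)$ does not depend on the choice of the terms $s,s'$, and the construction commutes with maps of $X$ and of $Y$. The images of the elements $\varphi_t\otimes\psi_t$ under $g$ therefore form a pseudo-solution.
\end{proof}

\section{A pre-classification by canonical rules}\label{sec:pre}

In Sections~\ref{sec:pre}--\ref{sec:algorithm} we assume that $\Gamma$ has no selector.

A \emph{cut rule} is a binary rule $F$, commuting with renaming, whose first input is marked by an initial segment of one fixed order. The segment and its complement are the two \emph{sides}. On inputs with all variables on one side, $F$ restricts to canonical rules $F_-$ and $F_+$.

\begin{lemma}\label{lem:cut}
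Let $\delta$ assign to every canonical rule one of its arguments, with $\delta(g^\pi)=\pi(\delta(g))$. Then there is a cut rule $F$ with $\delta(F_-)\ne\delta(F_+)$. It comes from a placement in which the copies of each variable form a bare set, and whose orders depend only on the input orders and the marking.
\end{lemma}

\begin{proof}
The map $f\mapsto\delta(f^{\st})$ is not a selector. So there are $f$ and $\pi:[m]\to[2]$ with $\delta((f^{\st})^\pi)\ne\delta((f^\pi)^{\st})$. Both rules apply $f$ to $m$ copies of two inputs. We connect their placements by steps of three kinds. In each step, the old and the new placement are the two sides of a placement that depends on a cut of one input.

\emph{Swapping.} Let copy $l$ directly precede copy $l'$ in $<_i$. Given an initial segment of copy $l$ for $<_i$, keep it before copy $l'$ and put the rest of copy $l$ directly after copy $l'$. By such steps we make the copies of the first input precede those of the second in every order.

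\emph{Interleaving.} Fix an input, an index $i$ and an initial segment $Z$ for $<_i$. Order the copies $(z,l)$ of this input with $z\in Z$ lexicographically by $(z,l)$, and let the others follow, ordered by $(l,z)$. Put $(z,l)\sqsubset_i(z',l')$ if $z\sqsubset_iz'$ and either $l=l'$ or $z\in Z$. This relation is transitive and contained in the new order. We take this step for both inputs and all $i$.

\emph{Merging.} The copies of an element of one input are now consecutive in all orders and have the same partial order relations. Identify them for the elements of an initial segment of $<_1$. The $\A$-structure becomes a free amalgam over this segment. We take this step for both inputs.

The final placement gives $(f^\pi)^{\st}$, so $\delta$ changes in some step. If the cut of that step is in the second input, exchange the inputs.
\end{proof}

\begin{lemma}\label{lem:kernel}
Every canonical rule has a set of \emph{essential} arguments such that two variables are equal in the output if and only if they are equal in all essential inputs.
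\end{lemma}

\begin{proof}
First, $\Aut(B)$ is primitive. If an invariant equivalence relation relates $x\neq y$, then it relates $y$ to a twin of $y$ over $x$. So it relates all unrelated pairs on which all orders agree. Any two points form such pairs with a common third point.

The kernel of a canonical rule on $B^m$ is invariant under $\Aut(B)^m$. Suppose that it relates $u$ and $u'$ with $u_i\ne u'_i$. Some automorphism fixes $u_i$ and moves $u_i'$, so the kernel relates two tuples that differ only in coordinate $i$. By primitivity it relates all such tuples. The remaining coordinates are the essential ones.
\end{proof}

\begin{proposition}\label{prop:pre}
At least one of the following holds.
\begin{enumerate}
\item $\Gamma$ is homomorphically equivalent to a reduct of $(\Q;<)$.
\item Every canonical rule maps injective inputs to an injective output, and some binary canonical rule has two essential arguments.
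\end{enumerate}
\end{proposition}

\begin{proof}
If a canonical rule has no essential argument, then $\Gamma$ has a constant endomorphism and (1) holds. So if neither (1) nor (2) holds, every canonical rule $g$ has exactly one essential argument $\delta(g)$. We show that this also implies (1). Let $F$ be given by Lemma~\ref{lem:cut}, with its cut in $<_j$. Call the side on which the first input is essential \emph{active}, and the other \emph{passive}.

The output of $F$ depends only on the sides, the first input on the active variables, and the second input on the passive variables. To see this, take two input pairs that agree in these data and put them on two copies of the variables. Amalgamate the first inputs over the active variables and the second inputs over the passive ones. The output identifies every variable with its copy.

Let $a$ be an injective type on $[n]$ in which $1,\dots,n$ is the order $<_j$ read from the active end. Put $a_{n+1}=a$ and $a_l=F(a,a_{l+1})$, with $\{1,\dots,l\}$ active. By downward induction, the restriction of $a_l$ to $\{l,\dots,n\}$ does not depend on $a$. So $b_n:=a_1$ satisfies every atomic $\Gamma$-formula that holds in some such $a$.

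By Ramsey's theorem and compactness there is $\omega:\Q\to B$ such that all increasing tuples of a given length are sent to one type, which also occurs on an increasing subtuple of some $b_n$. The pullback $\Gamma'$ of $\Gamma$ along $\omega$ is a reduct of $(\Q;<)$ and maps to $\Gamma$. Conversely, a finite subset of $B$ can be padded with unrelated points so that it occupies any given positions in a type $a$ as above. Hence an injection $B\to\Q$ that is monotone for $<_j$, read from the active end, is a homomorphism $\Gamma\to\Gamma'$.
\end{proof}

In Sections~\ref{sec:orders}--\ref{sec:algorithm} we assume case (2).

\section{The linear orders}\label{sec:orders}

\subsection{The behaviour of rules on the orders}

\begin{lemma}\label{lem:ignore}
Let $f:B^m\to B$ be equivariant, and let $u,u'\in B^m$ be bare tuples with no common entry. Then the comparison of $f(u)$ and $f(u')$ in $<_i$ depends only on the type of $(u,u')$ with respect to $<_1,\dots,<_r$.
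\end{lemma}

\begin{proof}
Take bare tuples $u^+,u^-$ that are unrelated to $u$ and $u'$, with entries directly above, respectively below, those of $u$ in all orders. The pairs $(u,u^+)$ and $(u^-,u)$ have the same type. So one of $f(u^+),f(u^-)$ is weakly above $f(u)$ and the other is weakly below. Both $(u^+,u')$ and $(u^-,u')$ have the type obtained from $(u,u')$ by erasing all relations except the orders. By transitivity, this type gives the same comparison as $(u,u')$.
\end{proof}

Consider finite sets with $N$ linear orders whose points are of two \emph{kinds}. Optionally, one kind is required to be an initial segment of a specified order. The \emph{pattern} of two distinct points is the vector in $\{+,-\}^N$ of their comparisons.

\begin{lemma}\label{lem:kinds}
Suppose that every such set is given a linear preorder in which the comparison of two points depends only on their kinds and pattern, and in which points of the same kind are never tied. Then:
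\begin{enumerate}
\item On each kind, the preorder is one of the $N$ orders or its reverse.
\item Either one kind always comes strictly before the other, or the preorder is one of the $N$ orders or its reverse on all points.
\end{enumerate}
\end{lemma}

In the first alternative of (2) we say that the preorder is \emph{split}.

\begin{proof}
(1) Let $P$ be the set of patterns for which the first point comes first. It contains exactly one of $\varepsilon$ and $-\varepsilon$. Let $\varepsilon,\varepsilon'\in P$, and let $\varepsilon''$ agree with them wherever they agree. These are the patterns of $(x,y)$, $(y,z)$ and $(x,z)$ for some three points, so $\varepsilon''\in P$. Thus $P$ is a subcube of half the size, and is defined by one coordinate.

(2) Let $<$ govern the first kind. Let $x$ be of the first kind and $y$ of the second. Suppose that $y<x$ but $x$ comes weakly before $y$. Every pattern allowed between the kinds is realised by $(x',y)$ for a new point $x'<x$ of the first kind. This point comes strictly before $y$, so the preorder is split. The case where $x<y$ but $x$ comes weakly after $y$ is symmetric.

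So if the preorder is not split, $<$ governs all pairs of different kinds. The same is true of the order governing the second kind. As the comparison between the kinds is not constant, these two orders are the same.
\end{proof}

It follows that on injective inputs each output order of a canonical rule is one of the input orders or its reverse. For a cut rule from Lemma~\ref{lem:cut}, take the sides as kinds. On injective inputs its output is injective, and each output order is split or follows one input order throughout.

Choose a unary canonical rule $e$ whose output uses as few of the $r$ input orders as possible. Replacing $e$ by a power, we may assume that its action on patterns is idempotent. Then $e$ keeps the orders in some set $J\subseteq[r]$ and replaces every other order by one of these or its reverse. Call an injective type \emph{normal} if $e$ does not change its orders.

Let $g$ be canonical and apply $e\circ g$ to normal inputs. Each output order in $J$ is, up to reversal, an order in $J$ of one input. By the minimality of $J$, every index $j\in J$ is used exactly once. Let $\delta_j(g)$ be the input that supplies order $j$. The maps $\delta_j$ commute with minors. The resulting signed permutation of $J$ can be undone by applying a power of $e\circ\hat g$, and this does not change the $\delta_j$.

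\begin{lemma}\label{lem:splice}
There is a partition of $J$ with the following property. For each part $A$ there is a cut rule $F_A$, with one side called active and the other passive, that maps an injective first input and a normal second input to a normal output such that:
\begin{itemize}
\item the orders in $J\setminus A$ are those of the second input;
\item each order in $A$ is split, and on the passive side it is that of the second input.
\end{itemize}
\end{lemma}

\begin{proof}
For a binary canonical rule $g$ let $Z(g)=\{j:\delta_j(g)=1\}$. Each such set is realised by a rule with normal outputs and trivial signed permutation. For three such rules, $g(g',g'')$ follows $g'$ on $Z(g)$ and $g''$ elsewhere. The projections give $J$ and $\emptyset$. So these sets form a Boolean algebra, and we take its atoms as parts. For an atom $A$ let $G_A$ be a rule as above with $Z(G_A)=A$.

Apply Lemma~\ref{lem:cut} to $\delta_j$ for some $j\in A$. On one side of the resulting $F$, all orders in $A$ are supplied by the first input; call this side active. On the other side they are all supplied by the second input. Compose $F$ with $e$ and with a unary canonical rule that undoes the signed permutation of the passive side.

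Each output order $i\in A$ is now split. Otherwise it would be order $i$ of the second input on the active side too. So we can put $F_A(a,b)=G_A(F(e(a),b),b)$. Here a cut of an order of $e(a)$ is a cut of a fixed order of $a$.
\end{proof}

\subsection{Determining the orders of a pseudo-solution}

\begin{definition}
Let $W\subseteq V$. A variable $x\in W$ is an \emph{$(i,+)$-extreme} of $W$ if there is an injective $(k+1)$-pseudo-solution in which $x<_iy$ for all $y\in W\setminus\{x\}$. An \emph{$(i,-)$-extreme} is defined with $>_i$. The set $W$ is \emph{good} if it has extremes for all $i$ and both signs.
\end{definition}

\begin{proposition}\label{prop:purify}
If all nonempty subsets of $V$ are good, then there are normal orders ${\prec}=(\prec_1,\dots,\prec_r)$ on $V$ and a $k$-pseudo-solution all of whose types induce $\prec$.
\end{proposition}

\begin{proof}
Apply $e$ to an injective pseudo-solution. We then treat the parts $A$ of Lemma~\ref{lem:splice} in turn. Let $\psi$ be the current normal $k$-pseudo-solution.

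Enumerate $V$ so that each $x_l$ is an extreme of $\{x_l,\dots,x_n\}$ for the order cut by $F_A$, in the direction of the active side. Let $\varphi_l$ witness this. From a type of $\varphi_l$ on $t\cup\{x_l\}$ we get a marked type on $t$, by declaring $x_l$ and everything beyond it to be active. This commutes with restriction, so $\varphi_l$ gives a $k$-pseudo-solution with marked types. In it, $x_l$ is active and $x_{l+1},\dots,x_n$ are passive.

Put $\psi_{n+1}=\psi$, and obtain $\psi_l$ from $\varphi_l$ and $\psi_{l+1}$ by the rule $F_A$, as in Lemma~\ref{lem:pseudo}. By downward induction, all types of $\psi_l$ agree on the orders in $A$ restricted to $\{x_l,\dots,x_n\}$. So these orders are determined in $\psi_1$. The other orders in $J$ are those of $\psi$, so parts treated earlier stay determined.
\end{proof}

\section{Cyclic operations for fixed orders}\label{sec:cyclic}

\subsection{Twin placements}

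An \emph{arrangement} is a linear preorder on $[m]$. Consider normal inputs that induce the same orders. In a \emph{twin placement}, the copies of each variable $z$ form a bare set and an interval in every order. Within this interval they are ordered and identified according to an arrangement $w(z)$, and the intervals are ordered like the variables.

For each equivariant polymorphism $f$, choose a unary canonical rule $n_f$ with normal outputs on injective inputs, such that $n_f\circ\hat f$ keeps the orders of normal types. We let $n_f$ depend only on the type of $\hat f$, so that $n_{f^\pi}=n_f$.

\begin{lemma}\label{lem:return}
For every finite $V$ there is a unary rule $\rho$ on the normal types over subsets of $V$ with the following properties.
\begin{enumerate}
\item Its action on the orders depends only on the orders and is idempotent.
\item Let $\prec$ be normal orders on $V$ fixed by $\rho$, and let $h$ be the rule given by an equivariant polymorphism $f$ and a twin placement. Then $\rho\circ n_f\circ h$ maps inputs inducing $\prec$ to a type inducing $\prec$.
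\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ignore}, the comparison of two variables in the output of $h$ depends only on their arrangements and their pattern. Giving all variables one arrangement, in a disjoint union of copies of a single input, defines a canonical rule. So variables with the same arrangement are never tied, and Lemma~\ref{lem:kinds} applies to any two arrangements. In particular the output of $h$ is injective.

Let $w_0$ be the arrangement that identifies all copies. On variables with this arrangement, $n_f\circ h$ keeps the orders. Call $i\in J$ \emph{loose} if, for some $f$ and $w$, the $i$-th output order of $n_f\circ h$ splits the kinds $w_0$ and $w$. An order that is not loose is kept on all pairs that involve a point of kind $w_0$. Since such a point can be inserted between any two points, it is kept on all pairs.

Let $f,w$ witness that $i$ is loose, and let $x\in V$. Replace $x$ by twins according to $w$, give all other variables the arrangement $w_0$, and apply $f$ and $n_f$. This unary rule moves $x$ to a fixed end in the orders that are split by $f,w$. Otherwise it leaves the orders in $J$ unchanged. Apply these rules for all $x\in V$ in a fixed sequence. Each split order then becomes this sequence or its reverse.

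Doing this for each loose $i$ gives $\rho$. It resets the loose orders to values that do not depend on the input, and keeps the other orders in $J$. Both claims follow.
\end{proof}

Fix normal orders $\prec$ on $V$ that are fixed by $\rho$. For $t\subseteq V$ with $|t|\le k$, let $D(t)$ be the set of types on $t$ inducing $\prec$. An \emph{operation} of $D$ is a rule with inputs and outputs in $D$. Its \emph{table} at $t$ is its action on $D(t)$.

\begin{proposition}\label{prop:cyclic}
$D$ has a $p$-ary operation all of whose tables are cyclic.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:cyclic}}

Choose a unary operation $\kappa$ of $D$ with $\kappa\circ\kappa=\kappa$ whose images $C(t)=\kappa(D(t))$ have the least total size. Every unary operation of $C$ then permutes each $C(t)$, and one of its powers is its inverse.

Let $2\le j\le k$. A \emph{$j$-operation} is a partial operation of $C$ that is defined on those tuples of types which agree on all subsets of size less than $j$. If $h$ is a $j$-operation, then $h^\circ=\hat h^{-1}\circ h$ is \emph{idempotent}: $h^\circ(a,\dots,a)=a$. The idempotent $j$-operations form a clone.

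For $|t|=j$, a \emph{fibre} is a set of all types in $C(t)$ with given restrictions to the proper subsets of $t$. The clone acts on every fibre.

\begin{lemma}\label{lem:fibre}
For every fibre, some idempotent $p$-ary $j$-operation is cyclic on it.
\end{lemma}

\begin{proof}
Suppose that this fails for a fibre over $t_0$. A finite idempotent algebra of size less than $p$ without a cyclic $p$-ary term has a subalgebra with a two-element quotient on which all terms are projections \cite{BK12}. Let $S_1,S_2$ be the two classes. For a $j$-operation $h$, call the coordinate onto which $h^\circ$ projects the \emph{leader} of $h$. It depends only on the table of $h$ at $t_0$ and commutes with minors.

\medskip\noindent\emph{Step 1: placements.}
Fix $y\in t_0$ and put $c=t_0\setminus\{y\}$. Let $\pi:[m]\to[n]$, $c'\subseteq c$ and $\mu\in\{0,1\}$. We define a twin placement of $m$ copies of $n$ inputs, in which copy $l$ is a copy of input $\pi(l)$. The copies of one input form a \emph{group}.

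All copies of a variable in $c'$ are identified. If $\mu=1$, the copies of $y$ in each group are identified, and the groups are ordered by their index. All other copies of a variable are distinct and ordered by their index. An identified element belongs to several copies.

The $\A$-structure is the union of the copies. It is obtained by free amalgamation, first within each group and then over $c'$. The inputs agree on $c'$ because $|c'|<j$.

If $j\ge3$, all inputs have the same partial orders, and we pull these back to the copies. If $j=2$, let $c=\{x\}$ and let $\Lambda$ be the closed $\prec_i$-interval with ends $x$ and $y$. We put a copy of $z$ below a copy of $z'$ in $\sqsubset_i$ in two cases:
\begin{itemize}
\item[(a)] they belong to the same group, $z\sqsubset_iz'$ holds in its input, and either they belong to the same copy or $\{z,z'\}\not\subseteq\Lambda$;
\item[(b)] they belong to different groups and $z\prec_ix\prec_iz'$.
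\end{itemize}
To check transitivity, take a chain of copies of $z,z',z''$. Suppose first that both steps are of form (a) in the same group. If $\{z,z''\}\not\subseteq\Lambda$, then (a) relates the ends. Otherwise $z'$ is interior to $\Lambda$, so the middle element belongs to only one copy. That copy contains both ends, and (a) relates them again. In the remaining cases, either exactly one step is of form (b), or the two steps meet in the identified $x$ and lie in different groups. Then (b) relates the ends. Each copy still induces its input, and the definition commutes with restriction.

Apply an equivariant polymorphism $f$ to this placement, followed by $\kappa\circ\rho\circ n_f$. By Lemma~\ref{lem:return} this gives an $n$-ary $j$-operation $H(f,\pi,c',\mu)$.

\medskip\noindent\emph{Step 2: changing the leader.}
Let $\xi(f)$ be the leader of $H(f,\mathrm{id},c,0)$. As $\xi$ is not a selector, there are $f$ and $\pi:[m]\to[2]$ with $\xi(f^\pi)\ne\pi(\xi(f))$.

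For $c'=c$, the joint type on $t_0$ is just the union of the copies. So at $t_0$, the table of $H(f,\pi,c,0)$ is that of $H(f,\mathrm{id},c,0)^\pi$. Since $n_{f^\pi}=n_f$, the table of $H(f,\pi,c,1)$ is that of $H(f^\pi,\mathrm{id},c,0)$. Hence $H(f,\pi,c,0)$ and $H(f,\pi,c,1)$ have different leaders. Such $f$ and $\pi$ exist for every choice of $y\in t_0$.

\medskip\noindent\emph{Step 3: choosing leaders independently.}
Let $K$ be a finite simplicial complex whose simplices have at most $k$ vertices, with a map to $V$ that is injective on each simplex. Call a family $(h_s)$, indexed by the simplices, \emph{admissible} if it commutes with restriction to faces and each $h_s$ is the table, at the image of $s$, of some idempotent binary $j$-operation. Let $Z(h)$ be the set of simplices over $t_0$ at which the leader is the first argument.

The projections are admissible, and so is $h(h',h'')$ for admissible $h,h',h''$. As in Lemma~\ref{lem:splice}, the sets $Z(h)$ therefore form a Boolean algebra.

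Let $s$ lie over $t_0$, and let $v\in s$ lie over $y$. Take $f,\pi$ from Step 2. For a simplex $s'$, let $c'$ be the image of $s'\cap(s\setminus\{v\})$. Let $h_{s'}$ be the table of $H(f,\pi,c',0)^\circ$. Let $h'_{s'}$ be the table of $H(f,\pi,c',\mu)^\circ$, where $\mu=1$ if and only if $v\in s'$.

Both families are admissible, because the placement on a face depends only on the identifications made at its own vertices. They differ only at simplices containing $v$, and they have different leaders at $s$. So the symmetric difference of $Z(h)$ and $Z(h')$ contains $s$ and consists of simplices containing $v$. The intersection of these sets over all $v\in s$ is $\{s\}$. Hence every set of simplices over $t_0$ is of the form $Z(h)$.

\medskip\noindent\emph{Step 4: canonisation.}
A \emph{label} is a triple $(t,a,b)$, where $a,b\in C(t)$ agree on all subsets of size less than $j$. Let $K_0$ be the disjoint union of one simplex for each label, with faces labelled by restriction. Regard $K_0$ as an ordered structure with one relation per label, in which every simplex is ordered by a fixed enumeration of $V$.

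Finite ordered relational structures form a Ramsey class \cite{AH,NR}. Applying this once for each label gives a structure $K$ such that every $d$-colouring of its labelled simplices has a copy of $K_0$ on which the colour depends only on the label. Keep only the simplices that lie in copies of $K_0$. Then $K$ is a complex as in Step 3, with labels that are compatible with faces.

By Step 3 there is an admissible family $(h_s)$ such that, at each simplex labelled $(t_0,a,b)$ with one of $a,b$ in $S_1$ and the other in $S_2$, the leader is the argument in $S_1$. Colour a simplex $s$ labelled $(t,a,b)$ by $h_s(a,b)$. On a suitable copy of $K_0$ the colour is a function $g(a,b)$ of the label.

The function $g$ commutes with restriction. Each of its values is a value of an idempotent $j$-operation on the same inputs, so it is idempotent and preserves $\Gamma$. Thus $g$ is an idempotent binary $j$-operation. But for $a\in S_1$ and $b\in S_2$, both $g(a,b)$ and $g(b,a)$ lie in $S_1$. So $g$ has no leader, a contradiction.
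\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cyclic}]
For $p$-ary $h$ and $g$ let
\[(h\diamond g)(\bar x)=h\bigl(g(x_1,\dots,x_p),\,g(x_2,\dots,x_p,x_1),\dots,g(x_p,x_1,\dots,x_{p-1})\bigr).\]
For idempotent $j$-operations, $h\diamond g$ is cyclic on a fibre as soon as $h$ or $g$ is. By Lemma~\ref{lem:fibre}, a single idempotent $j$-operation $h_j$ is therefore cyclic on all fibres over sets of size $j$.

We construct total operations $g_j$ of $C$ that are cyclic at all $t$ with $|t|\le j$. There is only one type on a single point, so $g_1$ can be a projection. Put $g_j=h_j\diamond g_{j-1}$. The $p$ inner values agree on all sets of size less than $j$, so $g_j$ is total and cyclic at those sets. At a set of size $j$ the inner values lie in one fibre, and rotating $\bar x$ rotates them. So $g_j$ is cyclic there too. Finally, $g_k(\kappa x_1,\dots,\kappa x_p)$ is the required operation of $D$.
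\end{proof}

\section{The algorithm}\label{sec:algorithm}

On an instance with variable set $V$, proceed as follows.
\begin{enumerate}
\item If $|V|\le1$, decide the instance directly.
\item If for some distinct $x,y$ there is no $(k+1)$-pseudo-solution with $x\ne y$, identify $x$ and $y$ and restart.
\item If some nonempty set of variables is not good, find an inclusion-minimal such set, identify all its variables and restart.
\item Accept.
\end{enumerate}

\begin{lemma}\label{lem:contract}
Let $W$ be an inclusion-minimal nonempty set that is not good. Then every solution is constant on $W$.
\end{lemma}

\begin{proof}
Let $a$ be a solution that is not constant on $W$. We find an extreme of $W$ for an arbitrary index $i$ and sign.

Let $g$ be a binary canonical rule with two essential arguments. After exchanging the arguments if necessary, its $i$-th output order follows an order of the first input, up to reversal, on pairs that both inputs separate. On pairs that only the second input separates, it follows an order of the second input, up to reversal. This is Lemmas~\ref{lem:ignore} and~\ref{lem:kinds} applied to the equivariant map $y\mapsto g(x_0,y)$, for a fixed $x_0\in B$.

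Let $W'\subsetneq W$ consist of the variables at which $a$ takes its extreme value on $W$, for the first of these orders and the required direction. By minimality $W'$ is good. So it has an extreme $x$ for the second of these orders and the required direction, witnessed by some $\varphi$. Applying $g$ to $a$ and $\varphi$ gives an injective pseudo-solution in which $x$ is the required extreme of $W$. Hence $W$ is good, a contradiction.
\end{proof}

\begin{proposition}\label{prop:algorithm}
The algorithm decides $\CSP(\Gamma)$ in polynomial time.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:pseudo} we can test in polynomial time whether a given variable is an extreme of a given set. To test whether all nonempty subsets of $U$ are good, take each index and sign and repeatedly delete an extreme of the current set. If we get stuck, the current set is not good. Otherwise, the first deleted element of any $W\subseteq U$ is an extreme of $W$. Removing variables from $U$ for as long as this test still fails gives a minimal set that is not good.

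When step 3 is reached, every pair is separated by some pseudo-solution. Combining these by a canonical rule with two essential arguments gives an injective pseudo-solution. So singletons are good, and every restart decreases $|V|$. The running time is therefore polynomial.

The identifications hold in every solution, by Lemma~\ref{lem:contract} in the case of step 3. So they do not affect satisfiability.

Suppose that the algorithm reaches step 4. Apply $\rho$ to the pseudo-solution of Proposition~\ref{prop:purify}. We obtain a $k$-pseudo-solution $\varphi$ with lists $L(t)\subseteq D(t)$, for orders fixed by $\rho$. With the operation of Proposition~\ref{prop:cyclic}, every $D(t)$ is an algebra in $\mathcal V$. Let $a_t$ be the image of $\varphi_t$ under the homomorphism $\F(L(t))\to D(t)$ that extends the inclusion.

Restriction maps are homomorphisms, so the types $a_t$ are compatible. The types that satisfy a given constraint form a subalgebra, so the $a_t$ satisfy all constraints. Any map $V\to B$ realising them is a solution.
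\end{proof}

\section{Main Results}\label{sec:main}

We now drop the assumptions made in Section~\ref{sec:pre}.

\subsection{An algebraic dichotomy}

Let $\mathbb S=(\{0,1\};\mathrm{1IN3})$. A \emph{pp-power} of $\Gamma$ is a structure on some $B^n$ whose relations are primitively positively definable in $\Gamma$. We say that $\Gamma$ \emph{pp-constructs} $\mathbb S$ if one of its pp-powers is homomorphically equivalent to $\mathbb S$. In that case $\CSP(\Gamma)$ is NP-hard \cite{BOP}.

\begin{theorem}\label{thm:algebraic}
The following are equivalent:
\begin{enumerate}
\item The model-complete core of $\Gamma$ has a pseudo-Siggers polymorphism.
\item $\Gamma$ has no selector.
\item $\Gamma$ does not pp-construct $\mathbb S$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (1)$\Rightarrow$(2) is Proposition~\ref{prop:selector}. The implication (3)$\Rightarrow$(1) holds for all $\omega$-categorical structures \cite{BP20,BOP}.

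For (2)$\Rightarrow$(3), let $\Gamma'$ be a pp-power with homomorphisms $\iota:\mathbb S\to\Gamma'$ and $\chi:\Gamma'\to\mathbb S$. The homomorphisms $\Gamma'\to\mathbb S$ form a compact space on which $\Aut(B)$ acts, so we may take $\chi$ to be invariant. For a polymorphism $f$ of $\Gamma$, the map $\chi\circ f\circ(\iota,\dots,\iota)$ is a polymorphism of $\mathbb S$, and hence a projection. Its coordinate depends only on the type of $f$ and commutes with minors. This defines a selector.
\end{proof}

\subsection{A complexity dichotomy}

The next theorem is the Bodirsky--Pinsker conjecture for the reducts of $B$. It implies Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:complexity}
Let $\Gamma$ be a first-order reduct of $B$ in a finite language. If the conditions of Theorem~\ref{thm:algebraic} hold, then $\CSP(\Gamma)$ is in P. Otherwise it is NP-complete.
\end{theorem}

\begin{proof}
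The problem is in NP, since we can guess a type on the variables. If (3) fails, it is NP-hard. Otherwise Proposition~\ref{prop:pre} applies. In its first case, $\Gamma$ has the same CSP as a reduct of $(\Q;<)$ that does not pp-construct $\mathbb S$. Such a CSP is in P by \cite{BK10}, in the algebraic form given in \cite[Chapter~12]{Bod21}. In the second case we use Proposition~\ref{prop:algorithm}.
\end{proof}

\begin{corollary}
Given $r$, the forbidden substructures of $\A$, and $\Phi$, one can decide which case of Theorem~\ref{thm:complexity} holds.
\end{corollary}

\begin{proof}
The type of an $m$-ary equivariant polymorphism is a finite table from types on $[k]\times[m]$ to types on $[k]$. The conditions on this table are compatibility with restriction, renaming and identification of variables, and preservation of $\Gamma$. So these types can be listed. If there is no selector, then by K\"onig's lemma there is none on the arities up to some bound, and a search will detect this.

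If there is a selector, then by Theorem~\ref{thm:algebraic} and its proof there is a pp-construction of $\mathbb S$ with $\chi$ constant on orbits. This is a finite certificate, and it can be checked because primitive positive formulas can be evaluated on types. We run both searches in parallel.
\end{proof}

Theorem~\ref{thm:algebraic} and this decision procedure do not use the special form of $\C$. They hold for the reducts of every finitely bounded homogeneous ordered Ramsey structure.

\end{document}
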